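\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ud}{\,\mathrm{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The local limit theorem for homogeneous spaces]{The Local Limit Theorem for Random Walks on Reductive Homogeneous Spaces}
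\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the local limit theorem for symmetric random walks with a rapidly decaying density on $G/H$, where $G$ is a real semisimple group and $H$ is an arbitrary reductive subgroup. The transition density is asymptotic to a positive multiple of $\sigma^n n^{-d/2}$. The integer $d$ does not depend on the walk, and we compute it from the roots of $G$ and $H$. For compact $H$ this is a theorem of Bougerol. We also show that for every closed unimodular subgroup $H$, for instance a discrete one, the subexponential factor is independent of the walk up to constants and a linear change of time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $G$ be a connected noncompact semisimple Lie group with finite center, $K$ a maximal compact subgroup, and $H$ a closed unimodular subgroup. Set $X=G/H$ and let $\pi$ be the representation of $G$ on $L^2(X)$. For $g\in G$, let $|g|$ be the distance from $K$ to $gK$ in $G/K$. We say that a function $f$ on $G$ \emph{decays fast} if $f(g)\ll_A e^{-A|g|}$ for every $A>0$. A probability measure $\mu$ on $G$ is called \emph{admissible} if it is symmetric and has a density that decays fast. Bounded symmetric densities of compact support are admissible, and so is the heat kernel of $G/K$ at any fixed time. We use the same letter for a measure and its density.

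An admissible measure drives the random walk $x\mapsto g_n\cdots g_1x$ on $X$, where the $g_i$ are independent of law $\mu$. For $n\geq 2$ its transition density is
$$p_n(x,y)=\int_H \mu^{*n}(g_y h g_x^{-1})\ud h,\qquad x=g_xH,\quad y=g_yH.$$
The local limit problem asks for the asymptotic behavior of $p_n(x,y)$ as $n\to\infty$. The exponential rate is the spectral radius $\sigma=\|\pi(\mu)\|$, so the problem is to find the correction to $\sigma^n$.

For $H=\{1\}$, and hence for compact $H$, this was solved by Bougerol \cite{Bo} in 1981. The correction is $n^{-r/2-|R|}$, where $r$ is the real rank of $G$ and $R$ is the set of indivisible positive restricted roots. Anker and Ji \cite{AJ} later found the size of the heat kernel of $G/K$ far from the diagonal, from which one can read off the order of magnitude of $p_n$ for that particular measure.

For noncompact $H$, the general results that we know concern the exponential scale. Benoist and Kobayashi \cite{BK} determined the reductive subgroups for which $\pi$ is tempered. Lutsko, Weich and Wolf \cite{LWW} and Wolf \cite{Wo} located the top of the spherical spectrum of $\pi$ for discrete $H$. Benoist and Liang \cite{BL} studied the exponential decay of the coefficients of $\pi$ for all closed subgroups. To our knowledge the polynomial correction was not known for general reductive $H$, nor was it known whether it depends on $\mu$. The second question is not a formality. Gerl \cite{Ge} conjectured that on a discrete group the exponent is the same for all symmetric walks, and Cartwright \cite{Ca} found a counterexample.

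In this paper, we solve the local limit problem for all reductive $H$ and all admissible $\mu$. No temperedness or sphericity is assumed, and no Plancherel formula for $X$ is used. In addition, we compare the corrections of any two admissible walks when $H$ is only closed and unimodular.

\subsection{The local limit theorem}\label{sec:llt}
Here we assume that $H$ is \emph{reductive}, that is, it has finitely many components and is stable under the Cartan involution attached to $K$. Choose Cartan subspaces $\Fa_H\subset\Fa$ for $H$ and $G$, with closed Weyl chambers $\Fa_H^+$ and $\Fa^+$. Let $\rho_H$ and $\rho$ be the half sums of the positive restricted roots, counted with multiplicity, and let $W$ be the Weyl group of $G$. For $Y\in\Fa$, denote by $Y^+$ the element of $WY\cap\Fa^+$. We identify $\Fa$ with its dual by the Killing form.

\begin{defn}\label{def:d}
Let $\lambda_X$ be the shortest element of the closed convex set
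$$\CA=\{\lambda\in\Fa^+\mid 2\rho_H(Y)\leq(\rho+\lambda)(Y^+)\ \text{for all}\ Y\in\Fa_H^+\},$$
and let $\CC=\{Y\in\Fa_H^+\mid 2\rho_H(Y)=(\rho+\lambda_X)(Y^+)\}$. We define
$$d=r-\dim\CC+\#\{\alpha\in R\mid\langle\alpha,\lambda_X\rangle=0\}+\#\{\alpha\in R\mid\alpha|_{\CC}=0\}.$$
\end{defn}

We will see in Section \ref{sec:cone} that $\CC$ is a convex polyhedral cone. The criterion of \cite{BK} says that $\pi$ is tempered exactly when $\lambda_X=0$. Table \ref{tab} gives some values of $d$.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|}
\hline
 & $G$ & $H$ & $d$\\
\hline
1 & arbitrary & compact & $r+2|R|$\\
\hline
2 & $G_1\times G_1$ & diagonal $G_1$ & $r/2+|R|$\\
\hline
3 & complex & split real form & $|R|$\\
\hline
4 & $\SL_{2k}(\BR)$ & $\Sp_{2k}(\BR)$ & $k^2-1$\\
\hline
5 & $\SL_{2k}(\BR)$ & $\mathrm{S}(\GL_k(\BR)\times\GL_k(\BR))$ & $k(2k+1)$\\
\hline
6 & $\SL_k(\BR)$ & $\SL_l(\BR)$, $l<k$ & $\min\{k^2-1,\,4(k-l)^2\}$\\
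\hline
7 & $\SO_0(p,q)$, $p\leq q+1$ & $\SO_0(p-1,q)$ & $3$\\
\hline
8 & $\SO_0(p,q)$, $p=q+2$ & $\SO_0(p-1,q)$ & $1$\\
\hline
9 & $\SO_0(p,q)$, $p\geq q+3$ & $\SO_0(p-1,q)$ & $0$\\
\hline
\end{tabular}
\medskip
\caption{The exponent $d$.}\label{tab}
\end{table}

\begin{thm}\label{thm:main}
Let $H$ be reductive and let $\mu$ be admissible. For all $x,y\in X$ there is a number $\Psi_\mu(x,y)\in(0,\infty)$ such that
$$p_n(x,y)\sim\Psi_\mu(x,y)\,\sigma^n\,n^{-d/2}\qquad(n\to\infty).$$
Moreover, $\sigma^{-n}n^{d/2}p_n$ is bounded on compact subsets of $X\times X$, uniformly in $n$.
\end{thm}

Since $p_n(x,x)$ is the $(n-2)$-nd moment of the spectral measure of $\pi(\mu)$ at the vector $\mu*\delta_x$, we obtain the following.

\begin{cor}
The series $\sum_n\sigma^{-n}p_n(x,y)$ diverges if and only if $d\leq 2$. The number $\sigma$ is an eigenvalue of $\pi(\mu)$ on $L^2(X)$ if and only if $d=0$, that is, $\lambda_X$ is regular and $\dim\CC=r$.
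\end{cor}

\begin{rmk}
Bougerol's exponent $r+2|R|$ is the largest possible value of $d$. It occurs exactly when $2\rho_H(Y)<\rho(Y^+)$ for all nonzero $Y\in\Fa_H^+$, the strict inequality studied in \cite{MO}. Lines 2, 3 and 5 of Table \ref{tab} show that the exponent can change even when $\pi$ is tempered.
\end{rmk}

\subsection{General closed subgroups}
For a discrete subgroup there is no formula for the correction in terms of roots. Nevertheless, the correction is an invariant of $X$.

\begin{thm}\label{thm:stable}
Let $H$ be a closed unimodular subgroup. Let $\mu,\mu'$ be admissible, with transition densities $p_n,p'_n$ and spectral radii $\sigma,\sigma'$. For $x,y\in X$ there is $C>0$ such that
$$\sigma^{-N}p_N(x,y)\leq C\,(\sigma')^{-n}p'_n(x,y)\qquad\text{whenever } n\geq C \text{ and } N\geq Cn.$$
In particular, if $p_n(x,y)\asymp\sigma^nn^{-a}$ for one admissible measure, then the same holds, with the same $a$, for all of them.
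\end{thm}

Taking $\mu'$ to be the heat kernel, we see that for discrete $H$ every admissible walk is governed by the heat kernel of the locally symmetric space $K\backslash G/H$. The theorem may be compared with the stability theorem of Pittet and Saloff-Coste \cite{PS} for finitely generated groups. Their theorem compares the return probabilities themselves, so it does not see the correction when $\sigma<1$.

\begin{rmk}
Our proofs need both the symmetry of $\mu$ and its density. We prove nothing here for nonsymmetric or singular measures.
\end{rmk}

\subsection{Organization of the paper}
In Section \ref{sec:strategy}, we state four propositions and deduce Theorem \ref{thm:main} from them. The first is proved in Section \ref{sec:top}, the second in Section \ref{sec:renewal}, and the last two in Section \ref{sec:model}. In Section \ref{sec:examples}, we compute the entries of Table \ref{tab}. Theorem \ref{thm:stable} is proved in Section \ref{sec:general}.

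\section{The strategy}\label{sec:strategy}

We first cut the walk at the steps where it is bi-$K$-invariant. This leads to a renewal equation for its spherical transform, which shows that the transform is nearly Gaussian at the top of the spectrum of $X$. Next we write down an explicit kernel on $G$ with nearly the same transform. The spectral measure of $X$ is unknown to us, but it shows that the walk and the explicit kernel have nearly the same integral over $H$. The integral of the explicit kernel is then computed in polar coordinates.

Unless stated otherwise, $H$ is only assumed to be closed and unimodular.

\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. Let $\Sigma^+\supset R\supset\Delta$ be the positive, indivisible positive and simple restricted roots, with multiplicities $m_\alpha$. Let $\iota$ be the opposition involution. Define $\kappa(g)\in\Fa^+$ and $\ba(g)\in\Fa$ by $g\in Ke^{\kappa(g)}K$ and $g\in Ke^{\ba(g)}N$, where $N$ is the unipotent subgroup attached to $\Sigma^+$. Then
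$$|\kappa(g_1gg_2)-\kappa(g)|\leq|g_1|+|g_2|,\qquad |\ba(g_1g)-\ba(g)|\leq|g_1|.$$
In polar coordinates the Haar measure of $G$ is $J(Z)\ud k\ud Z\ud k'$, where $J=\prod_{\alpha\in\Sigma^+}(2\sinh\alpha)^{m_\alpha}$.

For $\lambda\in\Fa_\BC$, let $\varphi_\lambda(g)=\int_Ke^{(\lambda-\rho)(\ba(gk))}\ud k$ be the spherical function (see \cite{He}, \cite{GV}). It is $W$-invariant in $\lambda$, log-convex for real $\lambda$, and satisfies $\varphi_\lambda(g^{-1})=\varphi_{\iota\lambda}(g)$. In particular,
\begin{equation}\label{eq:tube}
|\varphi_\lambda|\leq\varphi_{\re\lambda}\leq\varphi_{\lambda'}\quad\text{if }\re\lambda\in\conv(W\lambda').
\end{equation}
For $\lambda,Z\in\Fa^+$, with $\lambda$ in a bounded set, we have
\begin{equation}\label{eq:size}
e^{(\lambda-\rho)(Z)}\ll\varphi_\lambda(e^Z)\leq e^{\lambda(Z)}\varphi_0(e^Z)\ll\prod_{\alpha\in R}(1+\alpha(Z))\,e^{(\lambda-\rho)(Z)},
\end{equation}
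the last bound being due to Anker (see \cite[Section 2.2]{AJ}). For a measure $\gamma$ on $G$, put $\hat\gamma(\lambda)=\int\varphi_\lambda\ud\gamma$. The functional equation of $\varphi_\lambda$ gives
\begin{equation}\label{eq:product}
(\gamma*w*\gamma')^{\wedge}=\hat\gamma\,\hat w\,\hat\gamma'\quad\text{if $w$ is bi-$K$-invariant.}
\end{equation}

For $I\subset\Delta$, let $\Fa_I$ be the common kernel of the roots in $I$, and let $L_I$ be its centralizer. We write $K_I$, $W_I$, $R_I$, $\rho_I$, $J_I$ and $\varphi^I_\lambda$ for the objects attached to $L_I$, and $\bc_I$ for its Harish-Chandra function. Put $\rho^I=\rho-\rho_I$. Let $N^I$ and $\bar N^I$ be the unipotent radicals of the standard parabolic subgroup with Levi factor $L_I$ and of its opposite.

Fix a nonzero function $\chi\geq0$ in $C_c^\infty(G)$ that is symmetric and bi-$K$-invariant. For $x\in X$, put $\chi_x=\chi*\delta_x$, so that $\chi_x(gH)=\int_H\chi(ghg_x^{-1})\ud h$. Let $o=eH$.

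The commutative algebra $L^1(K\backslash G/K)$ acts on $L^2(X)^K$. Its spectrum $S$ is a closed set of positive definite spherical functions. We label them, in a Borel way, by parameters $\lambda$ with $\re\lambda\in\Fa^+$; the real parts are bounded. For a finite measure $\gamma$ on $G$, the compression of $\pi(\gamma)$ to $L^2(X)^K$ has norm $\sup_S|\hat\gamma|$, and
\begin{equation}\label{eq:spectral}
\langle\pi(\gamma)\chi_x,\chi_y\rangle=\int_S\hat\gamma\ud\omega_{x,y}.
\end{equation}
Here $\omega_{x,y}$ is the spectral measure of the pair $\chi_x,\chi_y$. These vectors are smooth, and the Casimir operator has eigenvalue $\langle\lambda,\lambda\rangle-|\rho|^2$ at $\lambda$. Hence $\int(1+|\lambda|)\ud|\omega_{x,y}|<\infty$.

Let $\mu$ be admissible. Then $\mu^{*2}$ is continuous and positive at the identity. Since $G$ is connected, $\mu^{*n}$ is positive on any given compact set for all large $n$. So every function in $C_c(X)$ is bounded by a multiple of some $\pi(\mu)^j\chi_o$, and the spectral theorem gives
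\begin{equation}\label{eq:radius}
\|\pi(\mu)\|=\lim_{n\to\infty}\langle\pi(\mu)^{2n}\chi_o,\chi_o\rangle^{1/2n}.
\end{equation}

\subsection{The spherical transform of the walk}\label{sec:walk}

\begin{prop}\label{prop:top}
There is a real point $\lambda_0\in S$ such that $\re\lambda\in\conv(W\lambda_0)$ for all $\lambda\in S$. It lies in the support of $\omega_{o,o}$.
\end{prop}

For Zariski dense discrete subgroups the first assertion is a theorem of Wolf \cite{Wo}, based on \cite{LWW}; see also \cite{BL}. We use the proposition only as a tool, and include a proof because we need it for all closed unimodular $H$.

From now on, $I=\{\alpha\in\Delta\mid\langle\alpha,\lambda_0\rangle=0\}$. We write
$$\lambda-\lambda_0=\zeta=\xi+i\tau\quad(\xi,\tau\in\Fa),\qquad S_\delta=\{\lambda\in S\mid|\zeta|<\delta\}.$$
Let $m\geq2$ be so large that $\eta=\mu^{*m}$ is positive on the support of $\chi$. After multiplying $\chi$ by a small constant, we have
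$$\eta=\chi+\nu,\qquad\nu\geq0.$$
Put $s=\sigma^m=\|\pi(\eta)\|$, and let $\eta_n$ and $\nu_n$ be the transforms of $\eta^{*n}$ and $\nu^{*n}$.

\begin{prop}\label{prop:renewal}
There are $\theta\in(0,1)$, $\delta_0>0$, and holomorphic functions $a,\Lambda$ on the ball $|\zeta|<\delta_0$ with the following properties.
\begin{enumerate}
\item $\nu_n(\lambda_0)\ll(\theta s)^n$.
\item On the ball, $s^{-n}\eta_n=a\,e^{n\Lambda}+O(e^{-cn})$. For each $\delta>0$, the function $s^{-n}\eta_n$ tends to zero exponentially fast, uniformly on $S\smallsetminus S_\delta$.
\item We have $a(\lambda_0)>0$, the function $\Lambda$ is real on $S_{\delta_0}$, and
$$\Lambda(\lambda)=\zeta(b)+\tfrac12Q(\zeta)+O(|\zeta|^3).$$
Here $Q$ is a $W_I$-invariant quadratic form that is positive definite on $\Fa$, and $b\in\Fa_I$ satisfies $\alpha(b)>0$ for all $\alpha\in\Delta\smallsetminus I$.
\end{enumerate}
\end{prop}

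We record a consequence. For $\lambda\in S$, Proposition \ref{prop:top} shows that $\xi$ lies in the closed cone of vectors $-\sum_{\alpha\in\Delta}t_\alpha\alpha$ with all $t_\alpha\geq0$ and $\langle\xi,\alpha\rangle\geq0$ for $\alpha\in I$. On this cone $\xi(b)\leq0$. If $\xi(b)=0$, then $t_\alpha=0$ for $\alpha\notin I$, so $|\xi|^2=-\sum_{\alpha\in I} t_\alpha\langle\xi,\alpha\rangle\leq0$. By homogeneity,
\begin{equation}\label{eq:drift}
\xi(b)\leq-c|\xi|\quad\text{on }S.
\end{equation}
Taking real parts in (3), we get for small $\delta$
\begin{equation}\label{eq:gap}
-\Lambda(\lambda)\asymp|\xi|+|\tau|^2\quad\text{on }S_\delta.
\end{equation}

\subsection{The model kernel}\label{sec:defmodel}
Let $q_n$ be the $W_I$-invariant function on $\Fa$ whose spherical transform on $L_I$ is $e^{nQ/2}$. Thus, up to a positive constant,
\begin{equation}\label{eq:qdef}
q_n(Z)=\int_{\Fa}e^{-nQ(\tau)/2}\,\varphi^I_{-i\tau}(e^Z)\,|\bc_I(i\tau)|^{-2}\ud\tau.
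\end{equation}
Since $Q$ is $W_I$-invariant, it is the orthogonal sum of a form on $\Fa_I$ and of multiples of the Killing form on the irreducible factors of $L_I/K_I$ of noncompact type. So $q_n$ is the product of a Gaussian on $\Fa_I$ and of the heat kernels of these factors at times proportional to $n$, with their exponential decay in time removed. In particular $q_n>0$. The heat kernel bounds of \cite{AJ}, \cite{AO} give, for $n\geq1$ and $Z$ dominant for $L_I$,
\begin{equation}\label{eq:qbound}
q_n(Z)\ll n^{-r/2-|R_I|}\prod_{\alpha\in R_I}(1+\alpha(Z))\;e^{-\rho_I(Z)-c|Z|^2/n}.
\end{equation}

\begin{defn}
The model kernel $w_n$ is the bi-$K$-invariant function on $G$ given for $Z\in\Fa^+$ by
$$w_n(e^Z)=e^{-(\rho^I+\lambda_0)(Z)}\,q_n(Z-nb)\quad\text{if }|Z-nb|\leq n^{2/3},$$
and by $w_n(e^Z)=0$ otherwise.
\end{defn}

\begin{prop}\label{prop:transform}
There is a function $\bc^I$, holomorphic near $\lambda_0$ and positive at $\lambda_0$, such that for every small $\delta>0$ we have, uniformly for $\lambda\in S$,
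$$\hat w_n(\lambda)=1_{S_\delta}(\lambda)\,\bc^I(\lambda)\,e^{n\zeta(b)+nQ(\zeta)/2}+O\big((1+|\lambda|)e^{-cn^{1/3}}\big).$$
\end{prop}

\begin{prop}\label{prop:integral}
Let $H$ be reductive. Then $\lambda_0=\lambda_X$. For $g,g'\in G$, the sequence $n^{d/2}\int_Hw_n(ghg')\ud h$ has a finite positive limit. It is bounded uniformly for $g,g'$ in a compact set.
\end{prop}

\subsection{The comparison with the model}
In this subsection and the next, $H$ is reductive and we assume the four propositions. Put
$$P_n(x,y)=\langle\pi(\eta)^n\chi_x,\chi_y\rangle=\int_S\eta_n\ud\omega_{x,y},\qquad B_n=\int_S|\eta_n|\ud\omega_{o,o}.$$

\begin{lem}\label{lem:compare}
The sequence $s^{-n}n^{d/2}P_n(x,y)$ has a finite positive limit, and $B_n\ll s^n(1+n)^{-d/2}$.
\end{lem}

\begin{proof}
Fix a small $\delta$ and put $c_0=a(\lambda_0)/\bc^I(\lambda_0)>0$. By \eqref{eq:gap} we have $|\zeta|^2\ll-\Lambda$ on $S_\delta$. Hence on $S_\delta$,
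$$\big|a\,e^{n\Lambda}-c_0\,\bc^I\,e^{n\zeta(b)+nQ(\zeta)/2}\big|\ll(|\zeta|+n|\zeta|^3)\,e^{n\Lambda/2}\ll n^{-1/2}e^{n\Lambda/4}.$$
Let $M_x(t)=\int_{S_\delta}e^{t\Lambda}\ud\omega_{x,x}$, a bounded nonincreasing function of $t\geq0$. Propositions \ref{prop:renewal} and \ref{prop:transform} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:compare}
s^{-n}P_n(x,y)=c_0\langle\pi(w_n)\chi_x,\chi_y\rangle+O\Big(\sqrt{M_x(n/4)M_y(n/4)/n}+e^{-cn^{1/3}}\Big).
\end{equation}
We also have
$$\langle\pi(w_n)\chi_x,\chi_y\rangle=\int_G\int_G\chi(g_1)\chi(g_2)\int_Hw_n(g_1g_yhg_x^{-1}g_2)\ud h\ud g_1\ud g_2.$$
By Proposition \ref{prop:integral}, this is asymptotic to a positive multiple of $n^{-d/2}$.

Since $\re a\geq c$ on $S_\delta$, we have $M_x(n)\ll s^{-n}P_n(x,x)+e^{-cn}$. So \eqref{eq:compare} with $y=x$ yields
$$M_x(n)\ll n^{-d/2}+n^{-1/2}M_x(n/4).$$
Starting from $M_x\ll1$ and applying this $d$ times, we find $M_x(n)\ll n^{-d/2}$. The error in \eqref{eq:compare} is therefore $O(n^{-(d+1)/2})$, which gives the limit. Finally, $s^{-n}B_n\ll M_o(n)+e^{-cn}$.
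\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}\label{sec:proof}
Fix $l\in\{1,\dots,m\}$ and let $N=mq+l+1$. Then
$$p_N(x,y)=\langle\pi(\eta)^q(\mu*\delta_x),\mu^{*l}*\delta_y\rangle.$$
Expand $\eta^{*q}=(\chi+\nu)^{*q}$ into words, and group the words with at least two letters $\chi$ by the positions of the first and the last of them. This gives
\begin{equation}\label{eq:words}
p_N(x,y)=E_q+\sum_{i+j+n=q-2}T_{i,j,n},
\end{equation}
where $E_q$ comes from the $q+1$ words with at most one $\chi$, and
$$T_{i,j,n}=\langle\pi(\eta)^n(\chi*\nu^{*i}*\mu*\delta_x),\ \chi*\nu^{*j}*\mu^{*l}*\delta_y\rangle.$$

For $x,y$ in a compact set, both $\mu*\delta_x$ and $\mu^{*l}*\delta_y$ are bounded by $f*\chi_o$ for a single bi-$K$-invariant function $f\geq0$ that decays fast. The function $\chi*\nu^{*i}*f$ is bi-$K$-invariant. By \eqref{eq:tube}, \eqref{eq:product} and Proposition \ref{prop:renewal}(1), its transform is $O((\theta s)^i)$ on $S$. The words in $E_q$ are bounded in the same way. All the kernels involved are nonnegative, so \eqref{eq:spectral} gives
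\begin{equation}\label{eq:dom}
T_{i,j,n}\ll(\theta s)^{i+j}B_n,\qquad E_q\ll(q+1)(\theta s)^q.
\end{equation}

Similarly, $\chi_{go}\ll 1_{\{g'\mid\,|g'|\leq|g|+C\}}*\chi_o$, so $P_n(go,g'o)\ll e^{C(|g|+|g'|)}B_n$. For fixed $i,j$ we have
$$T_{i,j,n}=\int_G\int_GP_n(gx,g'y)\ud(\nu^{*i}*\mu)(g)\ud(\nu^{*j}*\mu^{*l})(g'),$$
and both measures have all exponential moments. By Lemma \ref{lem:compare} and dominated convergence, $s^{-n}n^{d/2}T_{i,j,n}$ converges. Its limit is positive when $i=j=0$. By \eqref{eq:dom},
$$s^{-q}q^{d/2}\,T_{i,j,q-2-i-j}\ll\theta^{i+j}(3+i+j)^{d/2}.$$
We may therefore pass to the limit in \eqref{eq:words}. This shows that $\sigma^{-N}N^{d/2}p_N(x,y)$ is locally uniformly bounded, and that it has a positive limit along each residue class modulo $m$.

The same argument applies with $m+1$ in place of $m$. Every class modulo $m$ meets every class modulo $m+1$ in an infinite set, so all these limits are equal. \qed

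\subsection{The summary}
It remains to carry out four steps.
\begin{enumerate}
\item Locate the top of the spectrum (Proposition \ref{prop:top}).
\item Solve the renewal equation (Proposition \ref{prop:renewal}).
\item Compute the transform of $w_n$ (Proposition \ref{prop:transform}).
\item Integrate $w_n$ over $H$ (Proposition \ref{prop:integral}).
\end{enumerate}
Only the last step uses that $H$ is reductive. Formulas \eqref{eq:words} and \eqref{eq:dom} hold without this assumption.

\section{The top of the spectrum}\label{sec:top}

\subsection{An asymptotic formula for spherical functions}
We need Langlands' lemma (see \cite[Chapter VII]{Kn}) with an error term. In this subsection $\lambda_0$ is an arbitrary element of $\Fa^+$, and $I$ is the set of simple roots orthogonal to it. We let $b\in\Fa_I$ be any vector with $\alpha(b)>0$ for $\alpha\in\Delta\smallsetminus I$. Put
$$\bc^I(\lambda)=\int_{\bar N^I}e^{-(\lambda+\rho)(\ba(u))}\ud u,\qquad\text{where }\int_{\bar N^I}e^{-2\rho^I(\ba(u))}\ud u=1.$$
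By the Gindikin--Karpelevich formula \cite[Chapter IV, Section 6]{He}, the integral converges absolutely and is nonzero when $\langle\re\lambda,\alpha\rangle>0$ for all $\alpha\in R\smallsetminus R_I$. In particular it is holomorphic and bounded for $\re\lambda$ near $\lambda_0$, and $\bc^I(\lambda_0)>0$.

\begin{lem}\label{lem:langlands}
There is $\delta>0$ such that
$$\varphi_\lambda(e^Z)=\bc^I(\lambda)\,e^{-\rho^I(Z)}\varphi^I_\lambda(e^Z)+O\big((1+|\lambda|)\,e^{-cn}\,e^{(\re\lambda-\rho)(Z)}\big)$$
whenever $\re\lambda\in\Fa^+$, $|\re\lambda-\lambda_0|<\delta$, $Z\in\Fa^+$, $|Z-nb|\leq n^{2/3}$, and $n$ is large.
\end{lem}

\begin{proof}
We may assume $I\neq\Delta$. Put $\psi_\lambda(g)=\int_{K_I}e^{(\lambda-\rho)(\ba(gk))}\ud k$. This function is right $N^I$-invariant, and on $L_I$ it is the spherical function $e^{-\rho^I\circ\ba}\varphi_\lambda^I$. We have $\varphi_\lambda(g)=\int_K\psi_\lambda(gk)\ud k$, and
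\begin{equation}\label{eq:lip}
|\psi_\lambda(g'g)-\psi_\lambda(g)|\ll(1+|\lambda|)\,|g'|\,\psi_{\re\lambda}(g)\quad\text{for }|g'|\leq1.
\end{equation}

Give the exterior algebra of $\mathrm{Lie}(G)$ its usual $K$-invariant inner product. Let $v$ be a unit vector in the top exterior power of $\mathrm{Lie}(N^I)$. Then $\|gv\|=e^{2\rho^I(\ba(g))}$, so
\begin{equation}\label{eq:tilt}
\psi_{\re\lambda}(g)=\|gv\|^t\,\psi_{\lambda'}(g),\qquad\lambda'=\re\lambda-2t\rho^I.
\end{equation}
Fix $t,\delta>0$ so small that $\lambda'$ is dominant and $\bc^I(\lambda')$ is bounded.

Let $D(k)=|\langle kv,v\rangle|$. If $D(k)\neq0$, then $k$ lies in $u(k)l(k)N^I$ for unique $u(k)\in\bar N^I$ and $l(k)\in L_I$. In that case $\|l(k)v\|=D(k)$ and $\|u(k)v\|=D(k)^{-1}$. The map $u\mapsto uv$ is a closed polynomial embedding of $\bar N^I$, so $\|\log u(k)\|\ll D(k)^{-C}$. Transferring the integral over $K/K_I$ to $\bar N^I$, we get
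\begin{equation}\label{eq:cK}
\int_K\psi_\lambda(l(k))\ud k=\int_{\bar N^I}\psi_{-\lambda}(u)\ud u=\bc^I(\lambda).
\end{equation}

There is $c_1>0$ such that $\alpha(Z)\geq c_1n$ for every root $\alpha$ of $N^I$. Put $\varepsilon=e^{-c_2n}$, with $c_2>0$ small compared with $c_1$. We split $K$ according to the size of $D(k)$.

If $D(k)<\varepsilon$, then $\|e^Zkv\|\leq e^{2\rho^I(Z)}(D(k)+e^{-c_1n})\leq2\varepsilon e^{2\rho^I(Z)}$. By \eqref{eq:tilt} and \eqref{eq:size}, these $k$ contribute to $\varphi_\lambda(e^Z)$ at most
$$(2\varepsilon)^te^{2t\rho^I(Z)}\varphi_{\lambda'}(e^Z)\ll\varepsilon^tn^Ce^{(\re\lambda-\rho)(Z)}.$$

If $D(k)\geq\varepsilon$, then $|e^Zu(k)e^{-Z}|\ll e^{-c_1n}\varepsilon^{-C}\leq\varepsilon$. By \eqref{eq:lip}, we may replace $\psi_\lambda(e^Zk)$ by $\psi_\lambda(e^Zl(k))$ at a total cost of $O((1+|\lambda|)\,\varepsilon\,\varphi_{\re\lambda}(e^Z))$. For $k'\in K_I$ we have $D(k'k)=D(k)$ and $l(k'k)=k'l(k)$. So the functional equation on $L_I$ gives
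$$\int_{D\geq\varepsilon}\psi_\lambda(e^Zl(k))\ud k=\psi_\lambda(e^Z)\int_{D\geq\varepsilon}\psi_\lambda(l(k))\ud k.$$
By \eqref{eq:tilt} and \eqref{eq:cK}, the last integral differs from $\bc^I(\lambda)$ by at most $\varepsilon^t\bc^I(\lambda')$. Since $\varphi_{\re\lambda}(e^Z)$ and $\psi_\lambda(e^Z)$ are both $O(n^Ce^{(\re\lambda-\rho)(Z)})$, all the errors have the required size.
\end{proof}

\subsection{The proof of Proposition \ref{prop:top}}
The argument uses positive eigenfunctions, as Sullivan \cite{Su} does for the Laplacian, and a fixed ray in a cone, as in Furstenberg \cite{Fu}.

The function $\hat\chi$ is the Laplace transform of the Abel transform of $\chi$, which is a nonzero, nonnegative, $W$-invariant element of $C_c^\infty(\Fa)$. So $\hat\chi$ is strictly convex on $\Fa$, satisfies $|\hat\chi(\lambda)|<\hat\chi(\re\lambda)$ for nonreal $\lambda$, and tends to $0$ at infinity in vertical tubes. Hence, for $\lambda'\in\Fa$ and $\delta>0$,
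\begin{equation}\label{eq:peak}
\sup\{|\hat\chi(\lambda)|\ :\ \re\lambda\in\conv(W\lambda'),\ \mathrm{dist}(\lambda,W\lambda')\geq\delta\}<\hat\chi(\lambda').
\end{equation}

Let $s_0=\|\pi(\chi)\|$. Consider the cone of $K$-invariant positive Radon measures $\psi$ on $X$ with $\chi*\psi\leq s_0\psi$. Each function in $C_c(X)$ is bounded by a multiple of some $\chi^{*j}*\chi_o$. So the condition $\langle\psi,\chi_o\rangle=1$ cuts out a base of the cone that is compact in the vague topology. The base is not empty: it contains any limit point, as $z\uparrow1/s_0$, of the normalized functions $\sum_jz^j\chi^{*j}*\chi_o$.

The nonzero nonnegative elements $w$ of $C_c(K\backslash G/K)$ commute and preserve the cone. Choose a minimal nonzero closed convex subcone stable under all of them. By the Schauder--Tychonoff theorem, each $w$ has an eigenvector in it. The corresponding eigencone is stable, so by minimality it is the whole subcone. We obtain a common eigenmeasure $\psi$. It is proportional to $\chi^{*j}*\psi$ for every $j$, so it is a strictly positive continuous function.

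The eigenvalue of $w$ is $\int w\varphi$, where $\varphi(g)=\psi(o)^{-1}\int_K\psi(g^{-1}ko)\ud k$. Thus $\varphi$ is a positive spherical function. Every such function has the form $\varphi_{\lambda_1}$ with $\lambda_1\in\Fa^+$ (\cite{Fu}; see also \cite[Chapter XIII]{GJT}). By construction, $\hat\chi(\lambda_1)\leq s_0$. Put $\lambda_0=(\lambda_1+\iota\lambda_1)/2$.

Schur's test with the function $\psi$ gives $\|\pi(w)\|^2\leq\hat w(\lambda_1)\hat w(\iota\lambda_1)$ for $w\geq0$. Letting $w$ concentrate on a double coset, we get
$$|\varphi_\lambda|^2\leq\varphi_{\lambda_1}\varphi_{\iota\lambda_1}\qquad(\lambda\in S).$$
Fix $\lambda\in S$, and apply Lemma \ref{lem:langlands} with base point $\re\lambda$ and $Z=nb$. The leading coefficient is nonzero, so \eqref{eq:size} shows that $\re\lambda(b)\leq\lambda_0(b)$. By continuity this holds for all $b$ in the smallest closed face of $\Fa^+$ containing $\re\lambda$. For any $Z\in\Fa^+$, the average $Z'$ of $Z$ over the stabilizer of $\re\lambda$ in $W$ lies in this face. Therefore
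$$\re\lambda(Z)=\re\lambda(Z')\leq\lambda_0(Z')\leq\lambda_0(Z),$$
which means that $\re\lambda\in\conv(W\lambda_0)$.

By \eqref{eq:tube}, and since $\hat\chi$ is convex and $\iota$-invariant,
$$s_0=\sup_S|\hat\chi|\leq\hat\chi(\lambda_0)\leq\hat\chi(\lambda_1)\leq s_0.$$
So $\hat\chi(\lambda_0)=s_0$. By \eqref{eq:radius}, applied to a multiple of $\chi$, the supremum of $|\hat\chi|$ on the support of $\omega_{o,o}$ is also $s_0$. Now \eqref{eq:peak} forces $\lambda_0$ to lie in this support. \qed

\section{The renewal equation}\label{sec:renewal}

In this section we prove Proposition \ref{prop:renewal}. The decomposition $\eta=\chi+\nu$ is a form of the splitting technique of Nummelin \cite{Nu} and Athreya--Ney \cite{AN}. Here its purpose is to make the convolutions commute.

\subsection{The exponential rate}
Choose a bi-$K$-invariant function $f\geq2\eta$ that decays fast, and put $\theta=1-\hat\chi(\lambda_0)/\hat f(\lambda_0)$. Let $\gamma,\gamma'$ be positive measures with all exponential moments. By \eqref{eq:product}, at the point $\lambda_0$ we have
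\begin{equation}\label{eq:sandwich}
\hat\chi\,\hat\gamma\,\hat\gamma'\leq(\gamma*\eta*\gamma')^\wedge\leq\hat f\,\hat\gamma\,\hat\gamma',
\end{equation}
and hence
$$(\gamma*\nu*\gamma')^\wedge=(\gamma*\eta*\gamma')^\wedge-\hat\chi\,\hat\gamma\,\hat\gamma'\leq\theta\,(\gamma*\eta*\gamma')^\wedge.$$
Replacing the factors $\nu$ by $\eta$ one at a time, we get $\nu_n(\lambda_0)\leq\theta^n\eta_n(\lambda_0)$.

By \eqref{eq:sandwich}, the sequence $(\hat\chi\eta_{n-1})(\lambda_0)$ is supermultiplicative and the sequence $(\hat f\eta_{n-1})(\lambda_0)$ is submultiplicative. Fekete's lemma gives $\eta_n(\lambda_0)\asymp s_1^n$ for some $s_1>0$. Proposition \ref{prop:top} gives
$$\|\chi_o\|^{-2}\langle\pi(\eta)^n\chi_o,\chi_o\rangle\leq\eta_n(\lambda_0)\leq s^n,$$
so $s_1=s$ by \eqref{eq:radius}. Part (1) follows.

\subsection{The generating function}
Put $E(z,\lambda)=\sum_{n\geq0}\nu_n(\lambda)z^n$ and $F(z,\lambda)=z\,\hat\chi(\lambda)\,E(z,\lambda)$. Sorting the words in $(\chi+\nu)^{*n}$ by the first letter $\chi$ and using \eqref{eq:product}, we obtain the renewal equation
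\begin{equation}\label{eq:renewal}
\sum_{n\geq0}\eta_n(\lambda)z^n=\frac{E(z,\lambda)}{1-F(z,\lambda)}.
\end{equation}

Fix $z_1$ with $1/s<z_1<1/(\theta s)$. By (1) and \eqref{eq:tube}, the series $E$ converges and is uniformly bounded for $|z|\leq z_1$ and $\lambda\in S$. The same is true for $\lambda$ in a complex neighborhood of $\lambda_0$. Indeed, $\nu_n$ is log-convex on $\Fa$ and at most $\hat f^{\,n}$ there, so its exponential rate near $\lambda_0$ exceeds $\theta s$ by an arbitrarily small amount.

At $\lambda_0$, the left side of \eqref{eq:renewal} is finite for $0\leq z<1/s$ and tends to infinity as $z\uparrow1/s$. Hence $F(1/s,\lambda_0)=1$. The coefficients of $F(\cdot,\lambda_0)$ are nonnegative, and the coefficient of $z$ is positive. So $1/s$ is a simple zero of $1-F(\cdot,\lambda_0)$, and it is the only zero in a closed disc of some radius larger than $1/s$.

For $\lambda$ near $\lambda_0$, Rouch\'e's theorem gives a unique zero in the same disc. It depends holomorphically on $\lambda$, and we write it as $e^{-\Lambda(\lambda)}/s$ with $\Lambda(\lambda_0)=0$. The residue theorem now yields the first assertion of (2), with $a(\lambda_0)=(sE/\partial_zF)(1/s,\lambda_0)>0$.

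For $\lambda\in S\smallsetminus S_\delta$ we use the bound
$$|F(z,\lambda)|\leq\frac{|\hat\chi(\lambda)|}{\hat\chi(\lambda_0)}\,F(|z|,\lambda_0).$$
By \eqref{eq:peak}, this stays below a constant less than $1$ on a disc of radius larger than $1/s$. Cauchy's estimate gives the second assertion of (2).

\subsection{The Taylor expansion}
If $\lambda\in S$, then $\varphi_\lambda(g^{-1})=\overline{\varphi_\lambda(g)}$. Since $\chi$ and $\nu$ are symmetric, $F(\cdot,\lambda)$ has real coefficients. The unique zero above is then real, and so is $\Lambda(\lambda)$. Since $F$ is $W$-invariant in $\lambda$, the function $\Lambda$ is $W_I$-invariant. Its gradient $b$ at $\lambda_0$ therefore lies in $\Fa_I$, and its Hessian $Q$ is $W_I$-invariant.

By the definition of $\varphi_\lambda$, the coefficient of $z^j$ in $F$ is the Laplace transform of a positive measure $A_j$ on $\Fa$. These measures are $W$-invariant, and $A_1$ has a nonzero density. The equation for $\Lambda$ reads
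$$\sum_{j\geq1}s^{-j}\int_\Fa e^{\lambda(Z)-j\Lambda(\lambda)}\ud A_j(Z)=1.$$
Let $\mathbf E$ be the expectation for the probability measure $s^{-j}e^{\lambda_0(Z)}\ud A_j(Z)$ on pairs $(j,Z)$. Differentiating twice at $\lambda_0$, we find
$$b=\frac{\mathbf E[Z]}{\mathbf E[j]},\qquad Q(\tau)=\frac{\mathbf E[\tau(Z-jb)^2]}{\mathbf E[j]}.$$
The term $j=1$ shows that $Q$ is positive definite. For $\alpha\in\Delta\smallsetminus I$, with reflection $s_\alpha$, we have
$$2\int\alpha(Z)e^{\lambda_0(Z)}\ud A_j=\int\alpha(Z)\big(e^{\lambda_0(Z)}-e^{\lambda_0(s_\alpha Z)}\big)\ud A_j.$$
The integrand on the right is positive whenever $\alpha(Z)\neq0$. Hence $\alpha(b)>0$, and the proof of Proposition \ref{prop:renewal} is complete. \qed

\section{The model kernel}\label{sec:model}

\subsection{The computation of the transform}
We prove Proposition \ref{prop:transform}. For large $n$, a vector $Z$ with $|Z-nb|\leq n^{2/3}$ is dominant for $G$ if and only if it is dominant for $L_I$. For such $Z$ we have $J(Z)=J_I(Z)e^{2\rho^I(Z)}(1+O(e^{-cn}))$. By \eqref{eq:qbound} and \eqref{eq:drift}, for all $\lambda\in S$,
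\begin{equation}\label{eq:crude}
w_n(e^Z)\,e^{(\re\lambda-\rho)(Z)}\,e^{2\rho(Z)}\ll n^Ce^{\xi(Z)}\leq n^Ce^{-cn|\xi|}.
\end{equation}
Together with \eqref{eq:size}, this shows that $\hat w_n(\lambda)$ is exponentially small when $|\xi|\geq\delta$.

Suppose that $|\xi|<\delta$. We insert Lemma \ref{lem:langlands} in the integral defining $\hat w_n$. By \eqref{eq:crude}, the errors contribute $O((1+|\lambda|)e^{-cn})$. Since $\lambda_0$ and $b$ lie in $\Fa_I$, we have
$$e^{-\lambda_0(Z)}\varphi^I_\lambda(e^Z)=e^{n\zeta(b)}\varphi^I_\zeta(e^{Z-nb}).$$
So the main term is
$$\bc^I(\lambda)\,e^{n\zeta(b)}\int_{|Z|\leq n^{2/3}}q_n(Z)\,\varphi^I_\zeta(e^Z)\,J_I(Z)\ud Z,$$
where $Z$ runs over the chamber of $L_I$. Without the cutoff, the integral equals $e^{nQ(\zeta)/2}$. By \eqref{eq:qbound} and \eqref{eq:drift}, the error made in removing the cutoff is
$$\ll e^{-cn|\xi|}\int_{|Z|>n^{2/3}}(1+|Z|)^Ce^{|\xi||Z|-c|Z|^2/n}\ud Z\ll e^{-cn|\xi|+Cn|\xi|^2}e^{-cn^{1/3}}.$$
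For small $\delta$ this is $O(e^{-cn^{1/3}})$. Finally, $|e^{n\zeta(b)+nQ(\zeta)/2}|\leq e^{-cn(|\xi|+|\tau|^2)}$ for $|\xi|<\delta$, which is exponentially small outside $S_\delta$. \qed

\subsection{The cone}\label{sec:cone}
For the rest of this section $H$ is reductive. Put $K_H=K\cap H$. Up to a constant, the Haar measure of $H=K_H\exp(\Fa_H^+)K_H$ is $J_H(Y)\ud k\ud Y\ud k'$, where
$$J_H(Y)=e^{2\rho_H(Y)}\prod_{\beta}(1-e^{-2\beta(Y)})^{m_\beta}$$
and $\beta$ runs over the positive restricted roots of $H$. We extend $J_H$ by zero outside $\Fa_H^+$.

\begin{lem}\label{lem:A}
Let $\lambda\in\CA$ and let $\gamma$ be an admissible measure. Then
$$\|\pi(\gamma)\|\leq\limsup_{n\to\infty}\ \widehat{\gamma^{*n}}(\lambda)^{1/n}.$$
Moreover, $\lambda_0=\lambda_X$.
\end{lem}

\begin{proof}
For $Z\in\Fa^+$ and $t\geq1$, let $U(Z,t)=\{g\mid|\kappa(g)-Z|\leq t\}$. For fixed $t$, its volume is $\asymp e^{2\rho(Z)}$.

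Let $\kappa(g)=Z$. The function $\chi*\delta_g*\chi$ is bi-$K$-invariant and supported in $U(Z,C)$. It is also $O(e^{-2\rho(Z)})$. To see this, choose $\chi'\geq0$ in $C_c(K\backslash G/K)$ with $\chi'(g_1g_2)\geq\chi(g_2)$ for $|g_1|\leq1$. Then the value of $\chi*\delta_g*\chi$ at a point $g'$ is at most the average of $\chi'*\delta_g*\chi$ over $U(\kappa(g'),1)$, and the latter function has bounded total mass. Since $\lambda\in\CA$, we conclude from \eqref{eq:size} that
$$\langle\pi(g)\chi_o,\chi_o\rangle=\int_H\chi*\delta_g*\chi\ll e^{-2\rho(Z)}\,\mathrm{vol}_H(H\cap U(Z,C))\ll e^{(\lambda-\rho)(Z)}\ll\varphi_\lambda(g).$$
The first assertion follows by integrating against $\gamma^{*2n}$ and using \eqref{eq:radius}.

Next, let $Y\in\Fa_H^+$ and let $w$ be the indicator function of $U(tY^+,C)$, with $C$ large. Then $\chi*w*\chi\gg1$ on $U(tY^+,1)$. As $t\to\infty$,
$$e^{2t\rho_H(Y)}\ll\int_H\chi*w*\chi=\langle\pi(w)\chi_o,\chi_o\rangle\ll\hat w(\lambda_0)\ll t^Ce^{t(\rho+\lambda_0)(Y^+)}.$$
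Hence $\lambda_0\in\CA$. Now take for $\gamma$ the heat kernel at time one, whose transform is $e^{\langle\lambda,\lambda\rangle-|\rho|^2}$. Since $\lambda_0\in S$, the first assertion gives $|\lambda_0|\leq|\lambda|$ for all $\lambda\in\CA$.
\end{proof}

Put $\ell(Y)=2\rho_H(Y)-(\rho+\lambda_0)(Y^+)$ for $Y\in\Fa_H^+$. For dominant $\lambda$, the function $\lambda(Y^+)=\max_{w\in W}\lambda(wY)$ is convex. So $\ell$ is concave, piecewise linear and nonpositive, and its zero set $\CC$ is a convex polyhedral cone. Cover $\Fa_H^+$ by finitely many polyhedral cones on which $Y\mapsto Y^+$ is linear. Writing $Y$ in terms of generators of these cones, we see that
\begin{equation}\label{eq:hoffman}
\ell(Y)\leq-c\,\mathrm{dist}(Y,\CC).
\end{equation}

On $\CC$, the sum of the convex functions $\lambda_0(Y^+)$ and $\frac12m_\alpha|\alpha(Y)|$, for $\alpha\in\Sigma^+$, is linear. So each of them is linear, and no root changes sign on $\CC$. Thus $\CC$ lies in a single closed Weyl chamber. After conjugating $H$ by an element of $K$ that normalizes $\Fa$, we may assume $\CC\subset\Fa^+$.

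\begin{lem}\label{lem:b}
The vector $b$ belongs to $\CC$.
\end{lem}

\begin{proof}
If $b=Y+\sum_{\alpha\in I}t_\alpha\alpha$ with $Y\in\CC$ and $t_\alpha\geq0$, then $|b-Y|^2=-\sum t_\alpha\alpha(Y)\leq0$, and we are done.

Otherwise, Farkas' lemma gives $\xi\in\Fa$ with $\xi\geq0$ on $\CC$, $\langle\xi,\alpha\rangle\geq0$ for $\alpha\in I$, and $\xi(b)<0$. For small $t>0$, the element $\lambda=\lambda_0+t\xi$ is dominant. It also satisfies $\ell(Y)\leq t\xi(Y^+)$ on the finitely many generators used above, hence on all of $\Fa_H^+$. So $\lambda\in\CA$. But $\Lambda(\lambda)<0$ for small $t$, and Proposition \ref{prop:renewal}(2) gives $\limsup\eta_n(\lambda)^{1/n}<s$. This contradicts Lemma \ref{lem:A}.
\end{proof}

Let $V$ be the linear span of $\CC$, and let $I'$ be the set of simple roots that vanish on $V$. By Lemma \ref{lem:b}, $I'\subset I$. Definition \ref{def:d} now reads
$$d=d'-\dim V,\qquad\text{where }d'=r+|R_I|+|R_{I'}|.$$

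\subsection{Two limits}

\begin{lem}\label{lem:cartan}
Let $Z_n\in\Fa_{I'}$ satisfy $\alpha(Z_n)\to\infty$ for all $\alpha\in\Delta\smallsetminus I'$. Then $\kappa(ge^{Z_n}g')-Z_n$ converges for all $g,g'\in G$.
\end{lem}

\begin{proof}
Write $g=klu$ and $g'=\bar ul'k'$, with $k,k'\in K$, $l,l'\in L_{I'}$, $u\in N^{I'}$ and $\bar u\in\bar N^{I'}$. Since $e^{-Z_n}ue^{Z_n}\to1$, for large $n$ we can write $e^{-Z_n}ue^{Z_n}\bar u=\bar u_ng_n$, with $\bar u_n\to\bar u$ in $\bar N^{I'}$ and $g_n\to1$. Then
$$ue^{Z_n}\bar u=(e^{Z_n}\bar u_ne^{-Z_n})\,e^{Z_n}\,g_n,$$
and both outer factors tend to $1$. Hence $\kappa(ge^{Z_n}g')-\kappa(e^{Z_n}ll')\to0$. For large $n$, the vector $\kappa(e^{Z_n}ll')-Z_n$ is the Cartan projection of $ll'$ in $L_{I'}$.
\end{proof}

The next lemma is a case of the heat kernel asymptotics of \cite{AJ}. We derive it in the form we need.

\begin{lem}\label{lem:heat}
Let $z\in\Fa_{I'}$ satisfy $\alpha(z)>0$ for $\alpha\in I\smallsetminus I'$, and let $Z_n\to Z$ in $\Fa$. Then $n^{d'/2}e^{\sqrt n\rho_I(z)}q_n(\sqrt nz+Z_n)$ has a finite positive limit.
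\end{lem}

\begin{proof}
We use Harish-Chandra's theorem on the constant term (\cite[Section 5.9]{GV}; see also \cite[Section 2.2]{AJ}). It states that for $Y=tz+Z'$ with $Z'$ bounded and $t\to\infty$,
$$e^{(\rho_I-\rho_{I'})(Y)}\varphi^I_{i\tau}(e^Y)=\sum_{w\in W_{I'}\backslash W_I}\frac{\bc_I(iw\tau)}{\bc_{I'}(iw\tau)}\,\varphi^{I'}_{iw\tau}(e^Y)+O(e^{-ct}),$$
uniformly for regular $\tau\in\Fa$ with $|\tau|\leq1$. Let $\Pi_I=\prod_{\alpha\in R_I}\alpha$ and $\Pi=\Pi_I/\Pi_{I'}$. By the Gindikin--Karpelevich formula, $\Pi_I\bc_I$ is holomorphic near $0$ and positive at $0$, and $|\bc_I(i\tau)|^{-2}\ll\Pi_I(\tau)^2(1+|\tau|)^C$.

Replace $\tau$ by $\tau/\sqrt n$ in \eqref{eq:qdef}. The expression
$$n^{-(|R_I|-|R_{I'}|)/2}\,e^{\sqrt n\rho_I(z)}\,\varphi^I_{-i\tau/\sqrt n}(e^{\sqrt nz+Z_n})$$
is bounded uniformly in $n$ and $\tau$, by \eqref{eq:size} for $L_I$. For regular $\tau$ it converges to $\sum_we^{-iw\tau(z)}/\Pi(-iw\tau)$, times a positive constant independent of $\tau$. By dominated convergence and $W_I$-invariance, the limit in the lemma exists and is a positive multiple of
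$$\int_\Fa e^{-Q(\tau)/2-i\tau(z)}\,\Pi_I(i\tau)\,\Pi_{I'}(-i\tau)\ud\tau.$$

Let $Q^*$ be the form dual to $Q$. Up to a positive constant, this integral is the value at $z$ of $\Pi_{I'}(\partial)\Pi_I(-\partial)e^{-Q^*/2}$. The function $\Pi_I(-\partial)e^{-Q^*/2}$ is $e^{-Q^*/2}$ times a $W_I$-skew polynomial of degree $|R_I|$, which must be a multiple of $\Pi_I$. The multiple is positive, because $\partial_\alpha Q^*$ is a positive multiple of $\alpha$ for $\alpha\in R_I$. Finally, $\Pi_{I'}$ vanishes at $z$ to order equal to its degree, so
$$\Pi_{I'}(\partial)\big(\Pi_Ie^{-Q^*/2}\big)(z)=\big(\Pi_{I'}(\partial)\Pi_{I'}\big)\,\Pi(z)\,e^{-Q^*(z)/2}>0.\qedhere$$
\end{proof}

\subsection{The computation of the integral}
We now finish the proof of Proposition \ref{prop:integral}. Let $V'$ be the orthogonal complement of $V$ in $\Fa_H$. By Lemma \ref{lem:b}, we can use the coordinates
$$Y=Y_n+Y',\qquad Y_n=nb+\sqrt n\,z,\qquad z\in V,\quad Y'\in V'.$$
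Then $n^{d/2}\int_Hw_n(ghg')\ud h$ is, up to a constant, the integral over $K_H\times K_H\times V\times V'$ of
$$f_n(k,k',z,Y')=n^{d'/2}\,w_n(gke^Yk'g')\,J_H(Y).$$

We first bound $f_n$. Let $Y\in\Fa_H^+$ and $t=\mathrm{dist}(Y,\CC)$. Then $|Y'|\leq t$. The map $Y\mapsto Y^+$ is $1$-Lipschitz and fixes $\CC$, so $|Y^+-Y_n|\leq2t$. It follows that
$$\alpha(Y^+)\ll t\quad(\alpha\in R_{I'}),\qquad\alpha(Y^+)\ll\sqrt n|z|+t\quad(\alpha\in R_I),$$
and $|Y^+-nb|\geq\sqrt n|z|-2t$. For $g,g'$ in a compact set, $\kappa(gke^Yk'g')=Y^++O(1)$. By \eqref{eq:qbound} and \eqref{eq:hoffman},
\begin{equation}\label{eq:majorant}
f_n\ll n^{-(|R_I|-|R_{I'}|)/2}\prod_{\alpha\in R_I}(1+\alpha(Y^+))\;e^{\ell(Y)-c|Y^+-nb|^2/n}\ll e^{-c(t+|z|)}.
\end{equation}
In particular $f_n\ll e^{-c(|Y'|+|z|)}$. This proves the uniform bound and allows us to use dominated convergence.

It remains to find the pointwise limit. Let $\CT=\CC+\BR b$, a closed convex polyhedral cone with nonempty interior in $V$. If $z\notin\CT$, then $t\geq\sqrt n\,\mathrm{dist}(z,\CT)$, so $f_n\to0$ by \eqref{eq:majorant}. The boundary of $\CT$ has measure zero.

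Suppose that $z$ is in the interior of $\CT$. Let $\beta$ be a positive root of $G$ or of $H$ that does not vanish on $V$. It is nonnegative on $\CC$. So either $\beta(b)>0$, or $\beta(b)=0$ and $\beta(z)>0$. In both cases $\beta(Y_n)\to\infty$. This has three consequences.
\begin{enumerate}
\item By Lemma \ref{lem:cartan}, $\kappa(gke^Yk'g')=Y_n+Z_n$ with $Z_n$ convergent. In particular the cutoff in $w_n$ plays no role for large $n$.
\item Lemma \ref{lem:heat} applies to $z$. Since $\rho_I(b)=0$, the sequence
$$n^{d'/2}\,e^{(\rho+\lambda_0)(Y_n)}\,w_n(gke^Yk'g')$$
has a positive limit.
\item The sequence $e^{-2\rho_H(Y_n)}J_H(Y)$ converges. Its limit is positive if $\beta(Y')>0$ for every positive root $\beta$ of $H$ that vanishes on $V$.
\end{enumerate}
The condition in (3) holds on a nonempty open subset of $V'$, as one sees by projecting the interior of $\Fa_H^+$. The linear forms $2\rho_H$ and $\rho+\lambda_0$ agree on $\CC$, hence on $V$, so the exponential factors in (2) and (3) cancel. Thus $f_n$ converges almost everywhere, and its limit is positive on a set of positive measure. This establishes Proposition \ref{prop:integral}, and with it Theorem \ref{thm:main}. \qed

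\section{The examples}\label{sec:examples}

To identify $\lambda_X$ we use the following test. Suppose that $\lambda\in\CA$, and that $\lambda=Y^+$ for some $Y\in\Fa_H^+$ with $2\rho_H(Y)=(\rho+\lambda)(Y^+)$. Then every $\lambda'\in\CA$ satisfies $\langle\lambda',\lambda\rangle\geq|\lambda|^2$, so $\lambda=\lambda_X$.

\subsection{Lines 1--3}
In all three cases $\lambda_X=0$. In Line 1, $\CC=\{0\}$. In Lines 2 and 3 we have $2\rho_H(Y)=\rho(Y^+)$ for all $Y\in\Fa_H^+$. So $\CC=\Fa_H^+$, and no root vanishes on it. Its dimension is $r/2$ in Line 2 and $r$ in Line 3.

\subsection{Lines 4 and 5}
In Line 4, let $Y=(y_1,\dots,y_k,-y_k,\dots,-y_1)$ be dominant. Then $2\rho_H(Y)-\rho(Y)=\sum y_i$. So $\lambda_X=(\frac12,\dots,\frac12,-\frac12,\dots,-\frac12)$ and $\CC=\Fa_H^+$. We get $d=(k-1)+k(k-1)=k^2-1$.

In Line 5, let $N_1(t)$ and $N_2(t)$ count the entries less than $t$ in the two blocks of $Y$. Then
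$$\rho(Y^+)-2\rho_H(Y)=\frac12\int_\BR(N_1(t)-N_2(t))^2\ud t.$$
So $\lambda_X=0$, and $\CC$ consists of the $Y$ with two equal blocks. It has dimension $k-1$, and $k$ positive roots vanish on it. We get $d=k+k(2k-1)+k=k(2k+1)$.

\subsection{Line 6}
Put $e=2l-k$. Let $u_1\geq u_2\geq\cdots$ and $v_1\geq v_2\geq\cdots$ be the absolute values of the positive and of the negative entries of $Y$, padded with zeros. Then
$$2\rho_H(Y)-\rho(Y^+)=\sum_i\Big(\frac{e+1}{2}-i\Big)(u_i+v_i).$$
If $e\leq0$, then $\lambda_X=0$, $\CC=\{0\}$ and $d=k^2-1$.

If $e\geq1$, put $\lambda_i=-\lambda_{k+1-i}=\frac{e+1}2-i$ for $i\leq e/2$, and let the other entries of $\lambda$ be zero. The number $\frac{e+1}2-i-\lambda_i$ is zero for $i\leq\lceil e/2\rceil$ and negative otherwise. So $\lambda=\lambda_X$, and $\CC$ consists of the $Y$ with at most $\lceil e/2\rceil$ entries of each sign. Therefore
$$d=\big(k-2\lceil e/2\rceil\big)+\binom{k-2\lfloor e/2\rfloor}{2}+\binom{k-2\lceil e/2\rceil}{2}=4(k-l)^2.$$

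\subsection{Lines 7--9}
Here $r=\min\{p,q\}$. In the usual coordinates $\epsilon_1,\dots,\epsilon_r$,
$$2\rho_H(Y)-\rho(Y^+)=\sum_{i\leq\min\{p-1,q\}}\Big(\frac{p+q}{2}-1-i\Big)Y_i^+.$$
The entries of $\lambda_X$ are the positive parts of these coefficients, followed by one zero if $p\leq q$. There are four cases.
\begin{itemize}
\item If $p\geq q+3$, then $\lambda_X$ is regular and $\dim\CC=r$, so $d=0$.
\item If $p=q+2$, then $\dim\CC=r$ and only $\epsilon_r$ is orthogonal to $\lambda_X$, so $d=1$.
\item If $p=q+1$ or $p<q$, then $\CC$ spans $\ker\epsilon_r$. Both sets of roots in Definition \ref{def:d} are $\{\epsilon_r\}$, so $d=3$.
\item If $p=q$, then $\CC$ again spans $\ker\epsilon_r$. The two sets of roots are $\{\epsilon_{r-1}\pm\epsilon_r\}$ and the empty set, so $d=3$.
\end{itemize}

\section{General closed subgroups}\label{sec:general}

In this section we prove Theorem \ref{thm:stable}. Let $H$ be closed and unimodular, and put
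$$M(t)=\int_Se^{-t(|\xi|+|\tau|^2)}\ud\omega_{o,o}(\lambda).$$
This function is nonincreasing. Apart from the scaling of $\chi$, it does not depend on $\mu$. Since $\lambda_0$ lies in the support of $\omega_{o,o}$, we have $M(t)\gg_\varepsilon e^{-\varepsilon t}$ for every $\varepsilon>0$. So exponentially small errors are negligible compared with $M(Ct)$, for any fixed $C$. Proposition \ref{prop:renewal} and \eqref{eq:gap} now give, for large $n$,
$$M(Cn)\ll s^{-n}P_n(o,o)\leq s^{-n}B_n\ll M(cn).$$

Insert the upper bound in \eqref{eq:words} and \eqref{eq:dom}. The term $E_q$ and the terms with $i+j>q/2$ are exponentially small compared with $s^q$. The remaining terms give $\sigma^{-N}p_N(x,y)\ll M(cN)$.

For the lower bound, note that for every sufficiently large $j$, both $\mu^{*j}*\delta_x$ and $\mu^{*j}*\delta_y$ dominate a positive multiple of $\chi_o$. Write $N=j+j'+mn$, with $j,j'$ in a fixed finite set of such integers. Then $p_N(x,y)\gg P_n(o,o)$. Altogether, for large $N$,
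$$M(CN)\ll\sigma^{-N}p_N(x,y)\ll M(cN).$$
The same bounds hold for $\mu'$, with the same function $M$ and other constants. Since $M$ is nonincreasing, the theorem follows. \qed

\begin{thebibliography}{LWW}

\bibitem[AJ]{AJ}
J.-P. Anker, L. Ji,
{\it Heat kernel and Green function estimates on noncompact symmetric spaces.} Geom. Funct. Anal. 9 (1999), 1035--1091.

\bibitem[AO]{AO}
J.-P. Anker, P. Ostellari,
{\it The heat kernel on noncompact symmetric spaces.} Lie groups and symmetric spaces, Amer. Math. Soc. Transl. Ser. 2, vol. 210 (2003), 27--46.

\bibitem[AN]{AN}
K. B. Athreya, P. Ney,
{\it A new approach to the limit theory of recurrent Markov chains.} Trans. Amer. Math. Soc. 245 (1978), 493--501.

\bibitem[BK]{BK}
Y. Benoist, T. Kobayashi,
{\it Tempered reductive homogeneous spaces.} J. Eur. Math. Soc. 17 (2015), 3015--3036.

\bibitem[BL]{BL}
Y. Benoist, S. Liang,
{\it On the rate of exponential decay of coefficients on homogeneous spaces.} Preprint.

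\bibitem[Bo]{Bo}
P. Bougerol,
{\it Th\'eor\`eme central limite local sur certains groupes de Lie.} Ann. Sci. \'Ecole Norm. Sup. (4) 14 (1981), 403--432.

\bibitem[Ca]{Ca}
D. I. Cartwright,
{\it On the asymptotic behaviour of convolution powers of probabilities on discrete groups.} Monatsh. Math. 107 (1989), 287--290.

\bibitem[Fu]{Fu}
H. Furstenberg,
{\it Translation-invariant cones of functions on semi-simple Lie groups.} Bull. Amer. Math. Soc. 71 (1965), 271--326.

\bibitem[GV]{GV}
R. Gangolli, V. S. Varadarajan,
{\it Harmonic analysis of spherical functions on real reductive groups.} Springer, 1988.

\bibitem[Ge]{Ge}
P. Gerl,
{\it A local central limit theorem on some groups.} The First Pannonian Symposium on Mathematical Statistics, Lecture Notes in Statist. 8, Springer, 1981, 73--82.

\bibitem[GJT]{GJT}
Y. Guivarc'h, L. Ji, J. C. Taylor,
{\it Compactifications of symmetric spaces.} Progress in Mathematics 156, Birkh\"auser, 1998.

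\bibitem[He]{He}
S. Helgason,
{\it Groups and geometric analysis.} Academic Press, 1984.

\bibitem[Kn]{Kn}
A. W. Knapp,
{\it Representation theory of semisimple groups.} Princeton University Press, 1986.

\bibitem[LWW]{LWW}
C. Lutsko, T. Weich, L. L. Wolf,
{\it Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces.} arXiv:2402.02530.

\bibitem[MO]{MO}
K. Maeda, Y. Oshima,
{\it Square integrability of regular representations on reductive homogeneous spaces.} arXiv:2601.02188.

\bibitem[Nu]{Nu}
E. Nummelin,
{\it A splitting technique for Harris recurrent Markov chains.} Z. Wahrsch. Verw. Gebiete 43 (1978), 309--318.

\bibitem[PS]{PS}
C. Pittet, L. Saloff-Coste,
{\it On the stability of the behavior of random walks on groups.} J. Geom. Anal. 10 (2000), 713--737.

\bibitem[Su]{Su}
D. Sullivan,
{\it Related aspects of positivity in Riemannian geometry.} J. Differential Geom. 25 (1987), 327--351.

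\bibitem[Wo]{Wo}
L. L. Wolf,
{\it The limit cone and bounds on the growth indicator function.} arXiv:2511.06996.

\end{thebibliography}
\end{document}
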